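\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathbf M}
\newcommand{\cC}{\mathcal C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rstr}{\mathbin{\llcorner}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\asrk}{asrk}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Rank bounds and rigidity for coarse embeddings]{Sharp rank bounds and rigidity for coarse embeddings of symmetric spaces and Euclidean buildings}
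\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Y$ be products of symmetric spaces of non-compact type and thick Euclidean buildings. Bensaid proved that a coarse embedding $X\to Y$ forces $\rank X\le \rank Y$. We show that a coarse embedding, or just a regular map, $X\times\RR^m\to Y\times\RR^n$ forces either $\rank X<\rank Y$, or $\rank X=\rank Y$ and $m\le n$. This is optimal, holds for every proper cocompact CAT(0) space $Y$, and answers questions of Bensaid and of Hume--Mackay--Tessera. We then study the case of equal ranks. There the Weyl pattern of $X$ must embed in that of $Y$. If $X$ and $Y$ have the same Weyl group, every coarse embedding is at bounded distance from a product map that is totally geodesic on the irreducible factors of higher rank. Such rigidity was known for quasi-isometric embeddings, by work of Fisher--Whyte and Nguyen.
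\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper determines what a coarse embedding between symmetric spaces or Euclidean buildings forces on their ranks, and studies such embeddings when the ranks agree. We first review what is known.

\subsection{Coarse embeddings and the rank}
A map $f$ between metric spaces is a \emph{coarse embedding} if $d(f(x),f(x'))$ is bounded above and below by functions of $d(x,x')$ that tend to infinity. We work with the larger class of \emph{regular maps} \cite{BST}. Between graphs of bounded degree, these are the Lipschitz maps whose fibres have bounded cardinality.

Throughout, a \emph{space} is a geodesic metric space of bounded geometry. A \emph{model space} is a product of symmetric spaces of non-compact type and of thick, locally finite Euclidean buildings with cocompact affine Weyl group. Unlike in \cite{Ben}, Euclidean factors are always written separately. We denote by $T_3$ the $3$-regular tree.

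Horospheres give coarse embeddings $\RR^m\to\HH^{m+1}$, so the rank can drop under a coarse embedding. Developing a strategy of Gromov \cite[7.E$_2$]{Gro}, Bensaid \cite{Ben} showed that Euclidean factors are the only cause. Let $X$ be a model space of rank $k$, or a product of $k$ spaces of exponential growth. He proved that $X$ does not coarsely embed in a proper cocompact CAT(0) space or a mapping class group of rank less than $k$. He also proved that $X\times\RR$ does not coarsely embed in $Y\times\RR^n$ when $Y$ is a model space and $\rank Y+n\le k$.

The second result relies on a linear filling inequality in the target. Peteranderl \cite{Pet} has since established that inequality for CAT(0) spaces of finite asymptotic Nagata dimension, and Stadler \cite{Sta} has shown that it fails for some locally compact CAT(0) spaces.

Two later papers allow an extra factor in the target. Hume, Mackay and Tessera \cite{HMT} excluded regular maps $T_3^k\to(\HH^2)^{k-1}\times Z$ for $Z$ of subexponential growth. They left open whether the rank is monotone under regular maps, even for $T_3^3\to\HH^3\times\HH^3$. Hagen and Sisto \cite{HS} bounded the number of factors in a product of trees that coarsely embeds in a standard hierarchically hyperbolic space. Their bound ignores quasi-line factors and is sharp for mapping class groups. Their targets do not include irreducible model spaces of higher rank.

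In equal rank, quasi-isometric embeddings are very rigid \cite{FW,Ng}. The proofs start from the fact that flats are sent to quasi-flats, which can fail for a coarse embedding.

\subsection{Main results}
\begin{question}
Let $X,Y$ be model spaces. Which values of $\rank X$, $\rank Y$, $m$ and $n$ are compatible with a coarse embedding $X\times\RR^m\to Y\times\RR^n$?
\end{question}

We answer this through a statement about the asymptotic rank $\asrk$, recalled in Section \ref{s:regular}. It equals the rank for model spaces and for proper cocompact CAT(0) spaces. We write $\beta_Z$ for the growth function of $Z$.

\begin{thm}\label{t:main}
Let $X_1,\dots,X_k$, $k\ge1$, be spaces of exponential growth, let $Z$ be a space of subexponential growth, and let $Y,Z'$ be any spaces. Suppose that there is a regular map
\[X_1\times\dots\times X_k\times Z'\longrightarrow Y\times Z.\]
\begin{enumerate}
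\item Then $k\le\asrk Y$.
\item If $k=\asrk Y$, and $Y$ is a proper CAT(0) space or a combable group, then $\beta_{Z'}\preccurlyeq\beta_Z$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:lex}
Let $X$ be a model space, and let $Y$ be a model space or a proper cocompact CAT(0) space. If there is a regular map $X\times\RR^m\to Y\times\RR^n$, then
\[\rank X<\rank Y,\qquad\text{or}\qquad \rank X=\rank Y\ \text{ and }\ m\le n.\]
\end{cor}
\begin{proof}
By \cite[Theorem 1.1]{BN}, $T_3^k$ quasi-isometrically embeds in $X$ for $k=\rank X$. Apply Theorem \ref{t:main} with $Z'=\RR^m$ and $Z=\RR^n$.
\end{proof}

Every quadruple allowed by the corollary occurs. For equal ranks take $X=Y$. For ranks $k<l$, a horosphere gives a coarse embedding $(\HH^2)^k\times\RR^m\to(\HH^2)^{l-1}\times\HH^{m+2}$. These results settle Questions 6.2 and 6.5 of \cite{Ben}, and the problem from \cite{HMT} mentioned above. The method also answers the first part of Question 6.4 of \cite{Ben}.

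\begin{thm}\label{t:lattice}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group of real rank $r\ge2$, with finite centre and no compact factor. If $\Gamma$ has a regular map to $Y\times Z$, with $Z$ of subexponential growth, then $r\le\asrk Y$. In particular, for $n\ge3$, the group $\SL_n(\mathbb Z)$ does not coarsely embed in a symmetric space of rank less than $n-1$.
\end{thm}

\begin{question}
What does a coarse embedding between model spaces of equal rank look like?
\end{question}

The \emph{Weyl pattern} of a model space is the family of root hyperplanes in its model flat. As in \cite{FW}, a \emph{pattern embedding} from $X$ to $Y$ is a linear isomorphism of the model flats that sends each root hyperplane of $X$ to one of $Y$. We say that $X$ and $Y$ have the \emph{same type} if some linear isomorphism carries one pattern onto the other, that is, if their Weyl groups have the same Coxeter diagram.

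\begin{thm}\label{t:pattern}
Let $X,Y$ be model spaces of the same rank and let $Z$ have subexponential growth. If there is a regular map $X\to Y\times Z$, then there is a pattern embedding from $X$ to $Y$.
\end{thm}

For instance, $\SL_3(\RR)/\mathrm{SO}_3$ does not coarsely embed in $\HH^p\times\HH^q\times\RR^n$ for any $p,q,n$.

\begin{thm}\label{t:rigid}
Let $X,Y$ be irreducible model spaces of the same rank $r\ge2$. Assume that every pattern embedding from $X$ to $Y$ is conformal, which holds if $X$ and $Y$ have the same type. Let $Z$ have subexponential growth. Then the $Y$-component of every regular map $X\to Y\times Z$ is a quasi-isometric embedding, and lies at bounded distance from a totally geodesic embedding.
\end{thm}

For quasi-isometric embeddings $X\to Y$, these two statements are \cite[Theorem 1.8]{FW}. What we prove in Theorem \ref{t:rigid} is that the map cannot be distorted; the last assertion then follows from that theorem. For example, every coarse embedding of $\SL_n(\RR)/\mathrm{SO}_n$ in $\SL_n(\mathbb C)/\mathrm{SU}_n$, $n\ge3$, is close to a totally geodesic one. The building of $\SL_n(\mathbb Q_p)$ coarsely embeds in neither space, because its geodesics branch.

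Rank one has to be excluded from Theorem \ref{t:rigid}, since there are arbitrarily distorted coarse embeddings $\HH^2\to\HH^3$ \cite{BH}. Between spaces of the same type, rank one factors are the only source of flexibility.

\begin{thm}\label{t:split}
Let $X=\prod X_i$ and $Y=\prod Y_i$ be model spaces of the same type, written as products of irreducible factors, and let $f:X\to Y$ be regular. After a permutation of the $Y_i$, the factors $X_i$ and $Y_i$ have the same type and $f$ is at bounded distance from a product of regular maps $X_i\to Y_i$. On the factors of rank at least two, these maps can be taken to be totally geodesic embeddings.
\end{thm}

\begin{cor}
Let $2\le a_1\le\dots\le a_k$ and $2\le b_1\le\dots\le b_k$. Then $\prod\HH^{a_i}$ coarsely embeds in $\prod\HH^{b_i}$ if and only if $a_i\le b_i$ for all $i$.
\end{cor}
\begin{proof}
Sufficiency is clear. For necessity, combine Theorem \ref{t:split} with the monotonicity of asymptotic dimension under regular maps \cite{BST}.
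\end{proof}

We do not know whether coarse embeddings between irreducible model spaces of equal higher rank are still quasi-isometric when non-conformal pattern embeddings exist; see Question \ref{q:exotic}.

\subsection{Idea of the proofs}
A known counting argument shows that a coarse embedding of a tree is undistorted in most directions; see \cite{HuS,BH,HS}. Hagen and Sisto combine it with an induction to find bi-Lipschitz flats in asymptotic cones of their targets. We apply it to all pairs of points of a single random flat. Given one point of the pair, the other is spread over exponentially many positions, so the two images are unlikely to be close. Hence a random flat is undistorted up to a sublinear error. This proves Theorem \ref{t:main}(1).

For part (2), we show that the images of most parallel copies of this flat pass near one point of $Y$. In place of a linear filling inequality we use an iteration of Wenger's sub-Euclidean inequality, due to Kleiner and Lang \cite{KLa}.

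For Theorem \ref{t:rigid} we must control \emph{every} pair $x,x'$, so we take a random flat conditioned to contain both points. Between them it may not be random at all. However, if the root system is irreducible, it is random enough far from the two points, and also on two opposite half-spaces whose boundaries contain $x$ and $x'$. In these regions a local form of the analysis of Fisher and Whyte shows that the limit map is a homothety. Two parallel lines through $x$ and $x'$ are therefore sent to parallel geodesics. So we can slide the pair far away without changing the distance between its images, and there that distance is controlled.

\subsection{Organization of the paper}
Section \ref{s:background} fixes notation and states the results that we quote. Theorem \ref{t:main} is proved in Section \ref{s:product}. Section \ref{s:model} constructs random flats in model spaces and proves Theorem \ref{t:lattice}. Section \ref{s:equal} contains the proofs of Theorems \ref{t:pattern}, \ref{t:rigid} and \ref{t:split}. We end with two questions.

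\section{Background}\label{s:background}
\subsection{Regular maps and asymptotic cones}\label{s:regular}
Bounded geometry means that there is $\varepsilon>0$ such that, for each $t$, all balls of radius $t$ are covered by a bounded number of $\varepsilon$-balls. We fix such an $\varepsilon$ for each space. Let $\Vol A$ be the least number of $\varepsilon$-balls covering $A$, and put $\beta_X(t)=\sup_x\Vol B(x,t)$. Balls are closed. We write $\beta\preccurlyeq\beta'$ if $\beta(t)\le C\beta'(Ct+C)$ for some $C$. The growth of $X$ is \emph{subexponential} if $\log\beta_X(t)=o(t)$, and \emph{exponential} otherwise. Every space is quasi-isometric to a connected graph of bounded degree, so $\log\beta_X(t)=O(t)$.

A map $f$ is \emph{$L$-regular} if
\[d(f(x),f(x'))\le L\,d(x,x')+L\qquad\text{and}\qquad \Vol f^{-1}(A)\le L\Vol A\]
for all $x,x'$ and $A$. Coarse embeddings are regular, and so are compositions of regular maps.

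Let $f:X\to Y\times Z$ be $L$-regular, with $Z$ of subexponential growth. We always write $g:X\to Y$ for its first component. For all $x\in X$ and $R,\rho\ge0$,
\begin{equation}\label{e:vol}
\Vol\{x'\in B(x,R): d(g(x),g(x'))\le\rho\}\le e^{H\rho+\eta(R)}.
\end{equation}
Here $H>0$ depends only on $Y$, and $\eta(R)=o(R)$ depends only on $L$ and the spaces. Indeed, $f$ maps this set into the product of a ball of radius $\rho$ in $Y$ and a ball of radius $LR+L$ in $Z$.

An \emph{asymptotic cone} $X_\omega$ is an ultralimit of pointed spaces $(X,d/R_n,x_n)$, where $R_n\to\infty$ and the base points are arbitrary. With the base points $g(x_n)$ in $Y$, the map $g$ induces a Lipschitz map $g_\omega:X_\omega\to Y_\omega$.

The \emph{asymptotic rank} $\asrk Y$ is the supremum of those $k$ for which some asymptotic cone of $Y$ contains a bi-Lipschitz copy of a compact subset of $\RR^k$ of positive measure \cite{We2}. It is a quasi-isometry invariant. It equals the rank for model spaces \cite{KL} and for proper cocompact CAT(0) spaces \cite{Kle}, and it equals the geometric rank for mapping class groups \cite{BM}.

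\subsection{Model spaces and their Weyl patterns}
A model space $X$ of rank $r$ has a model flat $\A\cong\RR^r$ and a reduced root system $\Phi\subset\A^*$. Its Weyl pattern is $\{\ker\alpha:\alpha\in\Phi\}$. We single out certain isometric embeddings $\A\to X$, called \emph{charts}.
\begin{itemize}
\item For a symmetric space $G/K$ with base point $o$, the flat $\A$ is a Cartan subspace and $\Phi$ is the set of indivisible restricted roots. The charts are the maps $p\mapsto\gamma\exp(p)o$ with $\gamma\in G$.
\item For a building, $\Phi$ is chosen so that the walls of the Coxeter complex $\A$ are the hyperplanes $\{\alpha=j\}$ with $\alpha\in\Phi$ and $j\in\mathbb Z$. The charts are the type-preserving isomorphisms onto apartments, precomposed with arbitrary translations.
\item For a product, the charts are the products of charts.
\end{itemize}
Any two points lie in the image of a chart. Thick trees of bounded degree are quasi-isometric to $T_3$, so we may and do assume that tree factors are regular. A \emph{chart of $X_\omega$} is an ultralimit of maps $p\mapsto\iota_n(R_np)$, where the $\iota_n$ are charts of $X$. Any two points of $X_\omega$ can be written as $\iota(a),\iota(-a)$ for such a chart $\iota$.

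\begin{lem}\label{l:roots}
In \textup{(1)--(3)}, let $\Phi$ be irreducible.
\begin{enumerate}
\item For each $v\ne0$ in $\A$, the roots that do not vanish on $v$ span $\A^*$.
\item A linear automorphism of $\A$ that preserves each $\ker\alpha$ is scalar.
\item Let $a\in\A$, choose positive roots that are all non-negative on $a$, and let $\theta$ be the highest root. If $\theta(p)>\theta(a)$, then the roots $\alpha$ with $|\alpha(p)|>|\alpha(a)|$ span $\A^*$.
\item A linear isomorphism that carries a Weyl pattern onto another one maps each irreducible factor conformally onto an irreducible factor.
\end{enumerate}
\end{lem}
\begin{proof}
Recall that $\alpha-\beta$ is a root whenever $\alpha,\beta$ are non-proportional roots with $\langle\alpha,\beta\rangle>0$.

(1) Let $V\neq0$ be the span. A root $\beta\notin V$ vanishes on $v$. If $\beta$ were not orthogonal to some root $\alpha$ with $\alpha(v)\ne0$, one of $\alpha\pm\beta$ would be a root not vanishing on $v$, and then $\beta\in V$. So $\Phi\subset V\cup V^\perp$, and $V=\A^*$ by irreducibility.

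(2) Every root is an eigenvector of the transpose. Two non-orthogonal, non-proportional roots have the same eigenvalue, because their sum or difference is again an eigenvector. By irreducibility all eigenvalues agree.

(3) Suppose that these roots all vanish on some $v\ne0$. Then $\theta(v)=0$. By (1), the roots not orthogonal to $\theta$ span $\A^*$, so some root $\alpha$ has $\langle\alpha,\theta\rangle>0$ and $\alpha(v)\ne0$. Since $\theta$ is the highest root, $\alpha$ and $\beta=\theta-\alpha$ are positive roots. Neither vanishes on $v$, so $\alpha(p)\le\alpha(a)$ and $\beta(p)\le\beta(a)$. Adding gives $\theta(p)\le\theta(a)$, a contradiction.

(4) By (2), the automorphisms preserving each hyperplane of a pattern are those that are scalar on each irreducible factor. So the pattern determines the factors, and we may assume irreducibility. By (2) again, the automorphisms of the pattern with determinant $\pm1$ form a finite group. This group contains the Weyl group, so its only invariant inner products are the multiples of the given one. Thus the pattern determines the inner product up to scale.
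\end{proof}

Let $Y$ be a model space of rank $r$, let $N\subset\RR^r$ be a closed box, and let $h:N\to Y_\omega$ be continuous. Define
\[\Supp h=\{y\notin h(\partial N): h_*[N]\ne0\text{ in }H_r(Y_\omega,Y_\omega\setminus\{y\})\}.\]
This set is contained in $h(N)$ and is closed in $Y_\omega\setminus h(\partial N)$. We use the following results of Kleiner and Leeb. Sectors are closed Weyl sectors.

\begin{thm}[{\cite[Sections 4.4, 5 and 6.2]{KL}}]\label{t:KL}
The cone $Y_\omega$ is a complete, non-discrete Euclidean building with the same rank and Weyl pattern as $Y$. In its apartments, all translates of root hyperplanes are walls. Moreover:
\begin{enumerate}
\item Two sectors with the same tip $y$ lie, near $y$, in a common apartment.
\item Near each of its points $y$, the set $\Supp h$ coincides with a finite union of sectors with tip $y$.
\item If $h$ is injective, then $\Supp h=h(N\setminus\partial N)$.
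\end{enumerate}
\end{thm}

\subsection{Metric currents}\label{s:currents}
This subsection is needed only for Theorem \ref{t:main}(2). Fix $k\ge1$. Let $Y$ be a proper CAT(0) space, or a $k$-connected simplicial complex with a proper cocompact simplicial action of a combable group. Every combable group has such an action, and in both cases $Y$ satisfies coning inequalities up to dimension $k$; see \cite[Section 1.2]{KLa}. Also, a Lipschitz map to $Y$ from the vertex set of a cube complex of dimension at most $k+1$ extends, cell by cell, to a Lipschitz map with controlled constant.

A \emph{current} is a compactly supported integral current in the sense of \cite{AK}. We write $\|T\|$ for the mass measure of $T$ and $\M(T)$ for its total mass. The following facts are due to Ambrosio--Kirchheim \cite{AK} and Wenger \cite{We1,We2}; see also \cite{KLa} for this setting.
\begin{enumerate}
\item[(C1)] Let $V$ be a current and $y\in Y$. For almost every $s>0$ there is a current $V_s$, supported on the sphere of radius $s$ about $y$, with $\partial(V\rstr B(y,s))=(\partial V)\rstr B(y,s)+V_s$. Moreover $\int\M(V_s)\,ds\le\M(V)$.
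\item[(C2)] Every $k$-cycle is a boundary. Among the $k$-currents having the same boundary as a given one, there is one of least mass, called \emph{minimizing}. There is $\delta>0$ such that every minimizing $S$ satisfies $\|S\|(B(y,t))\ge\delta t^k$ for $y\in\spt S$ and $0<t<d(y,\spt\partial S)$.
\item[(C3)] Suppose that $\asrk Y\le k$. For all $\Lambda,\tau>0$ there is $t_0\ge1$ such that, for $t\ge t_0$, every $k$-cycle of mass at most $\Lambda t^k$ bounds a current of mass at most $\tau t^{k+1}$.
\end{enumerate}

\section{The domain has $k$ factors of exponential growth}\label{s:product}
In this section $X=X_1\times\dots\times X_k$. We may assume that the $X_i$ and $Z'$ are connected graphs of bounded degree. In these graphs and their products, we use the graph metric and measure volume by counting vertices. We give $\RR^k$ the sup norm.

\subsection{Two lemmas}
\begin{lem}\label{l:box}
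Let $f:X\to Y\times Z$ be $L$-regular. There is $c>0$ such that, for every large integer $R$, there are $1$-Lipschitz paths $\xi_i:\{0,\dots,R\}\to X_i$ whose product $\xi$ satisfies
\[d(g\xi(u),g\xi(v))\ge c|u-v|-o(R)\qquad\text{for all }u,v\in\{0,\dots,R\}^k.\]
The constant $c$ and the error term depend only on $L$ and the spaces.
\end{lem}
\begin{proof}
The growth function $\beta_i$ of $X_i$ is submultiplicative. By Fekete's lemma there is $h_i>0$ with $e^{h_it}\le\beta_i(t)\le e^{h_it+o(t)}$ for integers $t$. Enlarge $\eta(R)=o(R)$ so that $\beta_i(t)\le e^{h_it+\eta(R)}$ for $t\le R$, and so that \eqref{e:vol} holds for balls of radius $kR$.

Choose a ball $B(o_i,R)\subset X_i$ with $\beta_i(R)$ vertices. For each of its vertices $z$, fix a $1$-Lipschitz path $\{0,\dots,R\}\to X_i$ from $o_i$ to $z$. Let $z_i$ be a uniformly random vertex of this ball, independently for each $i$, and let $\xi_i$ be the path ending at $z_i$.

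Fix $u\ne v$. Exchanging them if necessary, we have $v_i-u_i=|u-v|$ for some $i$. Condition on the $z_j$ with $j\ne i$, and count the values of $z_i$ for which $d(g\xi(u),g\xi(v))\le\rho$. There are at most $\beta_i(u_i)$ choices for $\xi_i(u_i)$, and this choice determines $\xi(u)$. By \eqref{e:vol}, at most $e^{H\rho+\eta(R)}$ choices then remain for $\xi_i(v_i)$. Finally there are at most $\beta_i(R-v_i)$ choices for $z_i$. Dividing by $\beta_i(R)\ge e^{h_iR}$, and putting $h_0=\min h_i$, we get
\[\mathbb P\big(d(g\xi(u),g\xi(v))\le\rho\big)\le e^{H\rho-h_0|u-v|+3\eta(R)}.\]
For $\rho=(h_0|u-v|-3\eta(R)-\sqrt R)/H$ the right side is $e^{-\sqrt R}$. There are at most $(R+1)^{2k}$ pairs, so for large $R$ some $\xi$ avoids all these events.
\end{proof}

The next lemma is the argument by which Kleiner and Lang \cite{KLa} prove their higher rank Morse lemma. We include the proof because we can bound the density only at one point.

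\begin{lem}\label{l:morse}
Let $Y$ be as in Section \ref{s:currents}, with $\asrk Y\le k$. For each $\Lambda$ there is $t_0$ with the following property. Let $S,T$ be $k$-currents with the same boundary, with $S$ minimizing. If $y\in\spt S$ satisfies
\begin{equation}\label{e:density}
(\|S\|+\|T\|)(B(y,t))\le\Lambda t^k\qquad\text{for all }t\ge1,
\end{equation}
then $d(y,\spt T)\le t_0$.
\end{lem}
\begin{proof}
Put $\tau=2^{-k-2}\delta$, and let $t_0$ be given by (C3) for the constants $3^k\Lambda+4^{k+1}\tau$ and $\tau$. Let $\Sigma=S-T$. Call $t$ \emph{good} if there is a current $V$ such that $\M(V)\le\tau t^{k+1}$ and $\spt(\Sigma-\partial V)$ misses $B(y,t)$. Since $\Sigma$ is a boundary, all large $t$ are good.

Suppose that $t\ge t_0$ and that $4t$ is good, with current $V$. By (C1) there is $s\in(2t,3t)$ with $\M(V_s)\le4^{k+1}\tau t^k$. The cycle
\[\partial(V\rstr B(y,s))=\Sigma\rstr B(y,s)+V_s\]
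has mass at most $(3^k\Lambda+4^{k+1}\tau)t^k$, and it agrees with $\Sigma$ near $B(y,t)$. The filling given by (C3) shows that $t$ is good. By downward induction, $t_0$ is good.

Let $V$ be the current for $t_0$, and suppose that $d(y,\spt T)>t_0$. Choose $s\in(t_0/2,t_0)$ with $\M(V_s)\le2\tau t_0^k$. Then $S\rstr B(y,s)+V_s$ is a cycle. Subtracting it from $S$ cannot decrease the mass, so
\[\|S\|(B(y,s))\le\M(V_s)\le2\tau t_0^k<\delta(t_0/2)^k.\]
Since $\spt\partial S\subset\spt T$, this contradicts (C2).
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $f:X\times Z'\to Y\times Z$ be regular. Its restrictions to the slices $X\times\{w\}$ are uniformly regular.

For (1), apply Lemma \ref{l:box} to one slice, rescale by $R$, and pass to the ultralimit. We obtain a bi-Lipschitz embedding of $[0,1]^k$ in an asymptotic cone of $Y$. Hence $k\le\asrk Y$.

For (2), we may assume that $Y$ is as in Section \ref{s:currents}. Let $R$ be a large integer and $Q=[0,R]^k$. Fix a vertex $w_0\in Z'$, and take $\xi$ from Lemma \ref{l:box} for the slice through $w_0$. The constants below depend on neither $R$ nor $w_0$, and $C$ may change from line to line.

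\smallskip\noindent\emph{Step 1: a projection to $\RR^k$.}
Extend $(u,w)\mapsto g(\xi(u),w)$ to a $C$-Lipschitz map $G:Q\times Z'\to Y$. Define a $c^{-1}$-Lipschitz map $\pi:Y\to\RR^k$ by
\[\pi_i(y)=\min_{v\in Q}\big(v_i+c^{-1}d(y,G(v,w_0))\big).\]
Lemma \ref{l:box} gives $u_i-o(R)\le\pi_i G(u,w_0)\le u_i$ for $u\in Q$. So there is a constant $\kappa\in(0,1)$ such that, for large $R$,
\begin{equation}\label{e:close}
|\pi G(u,w)-u|\le R/10\qquad\text{for }u\in Q,\ w\in B:=B(w_0,\kappa R).
\end{equation}

\smallskip\noindent\emph{Step 2: many fillings of one cycle.}
For each vertex $w\in B$, choose a geodesic $\gamma_w$ from $w_0$ to $w$ and put
\[T_w=G_\#\big(Q\times\{w\}+(-1)^k\,\partial Q\times\gamma_w\big).\]
These $k$-currents all have the same boundary, and their masses are at most $CR^k$. Let $S$ be a minimizing current with this boundary. The currents $\pi_\#S$ and $\pi_\#T_{w_0}$ are top-dimensional in $\RR^k$ and have the same boundary, so they are equal. By \eqref{e:close}, the map $\pi G(\cdot,w_0)$ has degree one over $Q'=[R/3,2R/3]^k$. Therefore $Q'\subset\pi(\spt S)$.

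\smallskip\noindent\emph{Step 3: a point close to half of the fillings.}
Fix $\Lambda$ and $w$, and consider the points $y$ at which \eqref{e:density} fails for $S$ and $T_w$. By the Vitali covering lemma, they are covered by balls $B(y_j,5t_j)$ such that the balls $B(y_j,t_j)$ are disjoint and violate \eqref{e:density}. Thus $\sum t_j^k\le CR^k/\Lambda$. So $\pi$ maps all these points into a Borel set $E_w$ of Lebesgue measure at most $CR^k/\Lambda$.

Fix the constant $\Lambda$ so large that this is at most half the measure of $Q'$. By averaging, some $u\in Q'$ lies outside $E_w$ for at least half of the vertices $w\in B$. Choose $y\in\spt S$ with $\pi(y)=u$. For these $w$, Lemma \ref{l:morse} gives $d(y,\spt T_w)\le t_0$.

\smallskip\noindent\emph{Step 4: counting.}
By \eqref{e:close}, the set $G(\partial Q\times\gamma_w)$ is at distance at least $cR/5$ from $y$. So for large $R$, each of these $w$ comes with an integer point $u_w\in Q$ such that $d(y,g(\xi(u_w),w))\le C$. The vertices $(\xi(u_w),w)$ are distinct, and they lie in a ball of radius $(k+1)R$. Hence $f$ maps them into the product of $B(y,C)$ with a ball of radius $CR$ in $Z$. By regularity,
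\[\Vol B(w_0,\kappa R)\le C\beta_Z(CR).\]
As $w_0$ is arbitrary, $\beta_{Z'}\preccurlyeq\beta_Z$. \qed

\section{The domain is a model space or a lattice}\label{s:model}
\subsection{Random flats through given points}
The following lemma says that a random flat through prescribed points spreads out exponentially beyond every wall that has those points on one side. In buildings it uses the counting measure on flats, as in \cite{BCL}.

\begin{lem}\label{l:random}
Let $X$ be an irreducible model space and $\iota_0$ a chart. Let $D\subset\A$ be finite and non-empty, and let $Q\subset\A$ be bounded. There is a random chart $\iota$, with $d(\iota(b),\iota_0(b))\le1$ for all $b\in D$, that has the following property.

Let $p,q\in Q$ and $\alpha\in\Phi$. Put $m=\max_{D\cup\{p\}}\alpha$, and suppose that $s=\alpha(q)-m$ is positive. Let $\mathcal R\subset X\times X$ be a Borel set such that, for every ball $B$ of radius $1$,
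\[\Vol\{z':(z,z')\in\mathcal R\text{ for some }z\in B\}\le N.\]
Then $\mathbb P\big((\iota(p),\iota(q))\in\mathcal R\big)\le CN2^{-s}$, where $C$ depends only on $X$ and $|D|$.
\end{lem}
\begin{proof}
\emph{Symmetric spaces.} We may assume that $\iota_0(b)=\exp(b)o$. Let $\mu$ be a Haar measure on the unimodular group $G=\mathrm{Isom}_0(X)$, and put
\[\Omega_t=\{\gamma\in G:d(\gamma\iota_0(b),\iota_0(b))\le t\text{ for all }b\in D\}.\]
Take $\iota=\gamma\iota_0$ with $\gamma$ uniform in $\Omega_1$. Cover each ball $B(\iota_0(b),2)$ by boundedly many sets of diameter at most $1$. If $\gamma,\gamma'$ send each $\iota_0(b)$ into the same one of these sets, then $\gamma^{-1}\gamma'\in\Omega_1$. Hence $\mu(\Omega_2)\le C\mu(\Omega_1)$.

Let $u(t)$ be a non-trivial one-parameter subgroup tangent to the root space of $-\alpha$, normalized so that $t\mapsto u(t)o$ has unit speed. For all $b\in\A$,
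\[u(t)\iota_0(b)=\exp(b)\,u(te^{\alpha(b)})\,o.\]
For $t\in[0,e^{-m}]$, the element $u(t)$ thus moves each point of $\iota_0(D\cup\{p\})$ by at most $1$. Over the same range of $t$, the point $u(t)\iota_0(q)$ runs at constant speed along an isometric copy of the arc $\{u(t)o:0\le t\le e^s\}$. This arc spends a bounded time in each $\varepsilon$-ball, because $d(u(t)o,o)\to\infty$ as $|t|\to\infty$.

Let $\mathcal E\subset\Omega_1$ be the event in the statement. By the last paragraph, for each fixed $\gamma$ the proportion of $t\in[0,e^{-m}]$ with $\gamma u(t)\in\mathcal E$ is at most $CNe^{-s}$, and it is zero unless $\gamma\in\Omega_2$. Integrating over $\gamma$ and using right invariance gives $\mu(\mathcal E)\le CNe^{-s}\mu(\Omega_2)$, which suffices.

\smallskip\emph{Buildings.} All panels of a given type contain the same number of chambers. For trees this is our convention. In higher rank it holds because the residues of rank two are thick generalized polygons.

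Call a map from a set of chambers of $\A$ to the chambers of $X$ an \emph{isometry} if it preserves the Weyl distance. Every isometry extends to all chambers of $\A$ \cite[Theorem 5.73]{AB}. Two isometries that agree on a set agree on its convex hull (in the sense of galleries), since a minimal gallery is determined by its ends and its type.

Let $\varphi$ be an isometry defined on a convex set $\cC$, and let $e'\notin\cC$ be adjacent to $e\in\cC$. Then $\cC$ lies on the same side as $e$ of the wall between $e$ and $e'$. So we get an isometry by sending $e'$ to any chamber other than $\varphi(e)$ in the corresponding panel of $\varphi(e)$. It follows that the number of extensions of $\varphi$ to the convex hull of $\cC\cup\{e'\}$ is at least $2$ and does not depend on $\varphi$. By induction, the number of extensions to any larger finite convex set does not depend on $\varphi$.

For each $b\in D\cup Q$, choose a closed chamber $e_b$ containing $b$. Let $\cC_0$ be the convex hull of $\{e_b:b\in D\}$, and let $\cC$ be that of $\{e_b:b\in D\cup Q\}$. Choose uniformly one of the finitely many isometries on $\cC$ that agree with $\iota_0$ on $\cC_0$, and extend it to a chart $\iota$.

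Let $\cC_1$ be the hull of $\cC_0\cup\{e_p\}$, and $\cC_2$ the hull of $\cC_1\cup\{e_q\}$. Condition on $\iota|_{\cC_1}$, which determines $\iota(p)$. By the count above, $\iota|_{\cC_2}$ is uniform among the extensions of $\iota|_{\cC_1}$. Distinct extensions differ on $e_q$. To count them, build $\cC_2$ from $\cC_1$ by adding the chambers of a minimal gallery from $e_p$ to $e_q$ one at a time, taking convex hulls. The gallery crosses at least $s-1$ walls on which $\alpha$ is constant and greater than $m$. At each such crossing, the previous hull lies on one side of the wall and the new chamber on the other, so the number of extensions at least doubles.

Thus $\iota(e_q)$ is uniform on a set of at least $2^{s-1}$ chambers. A set of volume at most $N$ meets at most $CN$ chambers, and the estimate follows.
\end{proof}

\subsection{Generic flats in asymptotic cones}
\begin{prop}\label{p:generic}
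Let $X$ be a model space and let $f:X\to Y\times Z$ be regular, with $Z$ of subexponential growth. There is $c>0$ such that the following holds in every asymptotic cone. Let $\iota_0,\iota_1$ be charts of $X_\omega$, and let $D\subset\A$ be finite and non-empty. Then there is a chart $\iota$ of $X_\omega$, equal to $\iota_0$ on the convex hull of $D$, such that for all $p,q\in\A$ and $\alpha\in\Phi$,
\begin{align}
d(g_\omega\iota(q),g_\omega\iota(p))&\ge c\Big(\alpha(q)-\max_{D\cup\{p\}}\alpha\Big),\label{e:a}\\
d(g_\omega\iota(q),g_\omega\iota_1(p))&\ge c\Big(\alpha(q)-\max_{D}\alpha\Big).\label{e:b}
\end{align}
\end{prop}
\begin{proof}
After a bounded perturbation, $f$ is Borel. Put $c=(\log2)/(2H)$. Let $\iota_0,\iota_1$ come from sequences of charts $\iota_{0,n},\iota_{1,n}$. In each irreducible factor, apply Lemma \ref{l:random} to the components of $\iota_{0,n}$, of $R_nD$, and of the ball $B(0,R_n^2)\subset\A$. Let $\psi_n$ be the product of the resulting random charts, taken independently.

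Fix $p,q,\alpha$ such that $s=\alpha(q)-\max_{D\cup\{p\}}\alpha>0$. Let $X_i$ be the factor to which $\alpha$ belongs, and condition on the other components of $\psi_n$. The event
\[d\big(g\psi_n(R_np),g\psi_n(R_nq)\big)\le csR_n\]
is now a condition on the $X_i$-components of two points of $X$ at distance $R_n|p-q|$. By \eqref{e:vol}, Lemma \ref{l:random} applies to it with $N=e^{HcsR_n+o(R_n)}$. Its probability is therefore at most $2^{-sR_n/2+o(R_n)}$, which tends to $0$.

The same bound holds for the event $d(g\iota_{1,n}(R_np),g\psi_n(R_nq))\le csR_n$, where now $s=\alpha(q)-\max_D\alpha>0$. To see this, use \eqref{e:vol} at the point $\iota_{1,n}(R_np)$, and apply the lemma with its first point in $R_nD$ and with a set $\mathcal R$ of the form $X_i\times A$.

List the triples $(p,q,\alpha)$ with $p,q$ in a countable dense subset of $\A$. There are integers $m_n\to\infty$ and values of $\psi_n$ that avoid the events attached to the first $m_n$ triples. The limit chart $\iota$ satisfies \eqref{e:a} and \eqref{e:b} on the dense set, hence everywhere. It agrees with $\iota_0$ on $D$, hence on the convex hull of $D$, because geodesics in $X_\omega$ are unique.
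\end{proof}

Fix $c_0>0$ such that
\begin{equation}\label{e:c0}
c\max_{\alpha\in\Psi}|\alpha(v)|\ge2c_0|v|\qquad\text{for all }v\in\A\text{ and all }\Psi\subset\Phi\text{ spanning }\A^*.
\end{equation}

\begin{rem}\label{r:point}
Take $D=\{0\}$. Given $p,q,\alpha$, we may exchange $p$ and $q$ and change the sign of $\alpha$ to get $\alpha(q)\ge|\alpha(p)|$. The right side of \eqref{e:a} is then at least $\frac c2|\alpha(q-p)|$. So $g_\omega\iota$ is bi-Lipschitz on all of $\A$, with lower constant $c_0$. By \eqref{e:b}, $g_\omega\iota(q)\notin g_\omega\iota_1(\A)$ for $q\ne0$.
\end{rem}

\begin{rem}\label{r:joint}
In the proof, each requirement fails with probability tending to $0$, and only the regularity constant of $f$ is used. This has two consequences. First, $f$ may be replaced by a sequence of uniformly regular maps, and one chart serves for finitely many such sequences at once. Second, we may draw finitely many independent random charts in each irreducible factor. We can then arrange that \eqref{e:a} holds for each of their products, and that \eqref{e:b} holds for any two products $\iota,\iota_1$ with no component in common.
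\end{rem}

\subsection{Proof of Theorem \ref{t:lattice}}
Let $G$ be the Lie group and $X$ its symmetric space. Let $g:\Gamma\to Y$ be the first component of the regular map. Choose a Borel map $\pi:X\to\Gamma$ such that $\pi(z)o$ is an orbit point nearest to $z$. Let $X^{(n)}$ be the $\sqrt n$-neighbourhood of $\Gamma o$.

By \cite{LMR}, the orbit map $\Gamma\to X$ is a quasi-isometric embedding. So on $X^{(n)}$ the map $g\pi$ is Lipschitz up to an additive error $O(\sqrt n)$. The fibres of $\pi$ in $X^{(n)}$ have volume $e^{O(\sqrt n)}$. Hence $g\pi$ satisfies \eqref{e:vol} on $X^{(n)}$ for $R=O(n)$, with an error $o(n)$ in the exponent.

For $D=\{0\}$, the random chart above is $\psi(p)=\gamma\exp(p)o$, with $\gamma$ uniform in a fixed compact subset of $G$. The law of $\Gamma\gamma\exp(p)$ has a density, bounded independently of $p$, with respect to the invariant probability measure on $\Gamma\backslash G$. So $\mathbb P(\psi(np)\notin X^{(n)})\to0$ for each $p$.

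Now run the proof of \eqref{e:a} with $R_n=n$ and with sets $\mathcal R$ that involve only points of $X^{(n)}$, adding the events $\psi(np)\notin X^{(n)}$ to those to be avoided. By Remark \ref{r:point}, the maps $p\mapsto g\pi\psi_n(np)$ converge to a bi-Lipschitz map from a dense subset of $\A$ to an asymptotic cone of $Y$. The cone is complete, so this map extends to $\A$. Hence $r\le\asrk Y$. \qed

\section{The domain and the target have the same rank}\label{s:equal}
In this section $X$ and $Y$ are model spaces of rank $r$, and $f:X\to Y\times Z$ is regular, with $Z$ of subexponential growth. A \emph{wall} of $\A$ now means any translate of a root hyperplane.

\subsection{Proof of Theorem \ref{t:pattern}}
The next lemma is a local version of the analysis in \cite{FW}. There, walls are detected as intersections of bi-Lipschitz flats. Here they are detected by \eqref{e:b}.

\begin{lem}\label{l:walls}
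Let $\iota$ be a chart of $X_\omega$, and suppose that $h=g_\omega\iota$ is locally bi-Lipschitz on a convex open set $U\subset\A$. Let $E$ be the set of points of $U$ that have no neighbourhood mapped into an apartment.
\begin{enumerate}
\item The set $E$ is closed in $U$, and almost every line in any given direction misses it. In particular, $U\setminus E$ is connected and has full measure in $U$.
\item Let $p\in U\setminus E$ and $\alpha\in\Phi$. Then $h$ maps the germ at $p$ of $\{\alpha\le\alpha(p)\}$ onto the germ of a union of sectors with tip $h(p)$.
\item If $h$ is differentiable at $p\in U\setminus E$, then $Dh(p)$ is a pattern embedding.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Closedness is clear. Let $N\subset U$ be a cube centred at a point $p$, on which $h$ is bi-Lipschitz. By Theorem \ref{t:KL}, near $h(p)$ the set $h(N)$ is a finite union of sectors with tip $h(p)$. Near $h(p)$, any two of them lie in a common apartment, and so meet in a common face. Their union is a topological manifold, so each face of codimension one lies in exactly two of them.

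Therefore, near $p$, the set $E$ is mapped into the faces of codimension at least two. Since $h|_N$ is bi-Lipschitz, $E$ has zero $(r-1)$-dimensional Hausdorff measure. Its projection to any hyperplane is thus a null set.

(2) Choose $N$ so small that $h(N)$ lies in an apartment $F$, and with a face parallel to $\ker\alpha$. By invariance of domain, $h(N)$ is a neighbourhood of $h(p)$ in $F$. Put $N^-=N\cap\{\alpha\le\alpha(p)\}$. Apply Proposition \ref{p:generic} with $\iota_0=\iota_1=\iota$ and with $D$ the vertex set of $N^-$. We get a chart $\iota'$ such that $h'=g_\omega\iota'|_N$ equals $h$ on $N^-$ and, by \eqref{e:b}, maps $N\setminus N^-$ outside $h(\A)$. In particular $h(p)\notin h'(\partial N)$.

Let $q$ be an interior point of $N^-$. It is the only point of $N$ that $h'$ sends to $h(q)$. So $h'_*[N]$ and $h_*[N^-]$ have the same local class at $h(q)$, and this class is non-zero by Theorem \ref{t:KL}(3). Thus $h(q)\in\Supp h'$. Now $\Supp h'$ is closed near $h(p)$ and is contained in $h'(N)$. It follows that
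\[h(N^-)=F\cap\Supp h'\qquad\text{near }h(p).\]
By Theorem \ref{t:KL}(1) and (2), the right side is near $h(p)$ a union of faces of sectors of $F$ with tip $h(p)$. The left side is the closure of its interior in $F$, so it is a union of sectors there.

(3) The differential is invertible because $h$ is locally bi-Lipschitz. By (2), $h$ maps the germ of $p+\ker\alpha$ into the union of the walls through $h(p)$. So $Dh(p)(\ker\alpha)$ lies in the union of the root hyperplanes of $Y$, and is one of them.
\end{proof}

By Remark \ref{r:point}, some chart $\iota$ makes $h=g_\omega\iota$ bi-Lipschitz on $\A$. By Rademacher's theorem, $h$ is differentiable at some point outside $E$. Its differential there is a pattern embedding, which proves Theorem \ref{t:pattern}. \qed

\subsection{Proof of Theorem \ref{t:rigid}}
We assume the hypotheses of the theorem. The use of Gehring's theorem in the next proof follows \cite{FW}.

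\begin{lem}\label{l:homothety}
In the situation of Lemma \ref{l:walls}, there is $\lambda>0$ such that $d(h(p),h(q))=\lambda|p-q|$ for all $p,q$ in the closure of $U$.
\end{lem}
\begin{proof}
On a small ball in $U\setminus E$, the map $h$ is a bi-Lipschitz homeomorphism onto an open subset of an apartment. Its differential is almost everywhere a pattern embedding, hence conformal. So $h$ is $1$-quasiconformal there, and therefore smooth (by \cite{Geh}, or by Weyl's lemma if $r=2$).

For each root $\alpha$, the hyperplane $Dh(q)(\ker\alpha)$ now depends continuously on $q$ and takes finitely many values. So it is constant on the ball. By Lemma \ref{l:roots}(2), $Dh(q)=\lambda(q)T$ for a fixed linear isometry $T$. As $r\ge2$, the symmetry of second derivatives forces $\lambda$ to be constant on the ball.

Since $U\setminus E$ is connected, $h$ is locally a similarity on it, with a single ratio $\lambda$. A segment in $U\setminus E$ is therefore sent to a local geodesic of speed $\lambda$, which is a geodesic because $Y_\omega$ is CAT(0). By Lemma \ref{l:walls}(1), such segments approximate every segment in the closure of $U$.
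\end{proof}

We claim that, in every asymptotic cone,
\begin{equation}\label{e:lower}
d(g_\omega(x),g_\omega(x'))\ge c_0\,d(x,x')\qquad\text{for all }x,x'\in X_\omega.
\end{equation}
Write $x=\iota_0(a)$ and $x'=\iota_0(-a)$. Take $\iota$ from Proposition \ref{p:generic} with $D=\{a,-a\}$, and put $h=g_\omega\iota$. Consider the open set
\[\mathcal U=\big\{p\in\A:\text{ the roots }\alpha\text{ with }|\alpha(p)|>|\alpha(a)|\text{ span }\A^*\big\}.\]
If $\alpha(p)>|\alpha(a)|$, then \eqref{e:a} gives $d(h(q),h(q'))\ge c|\alpha(q-q')|$ for all $q,q'$ near $p$. By \eqref{e:c0}, $h$ is locally bi-Lipschitz on $\mathcal U$, with lower constant $c_0$. By Lemma \ref{l:homothety}, it is a homothety of ratio at least $c_0$ on the closure of every convex open subset of $\mathcal U$.

Let $\theta$ be as in Lemma \ref{l:roots}(3). That lemma, and the symmetry $\mathcal U=-\mathcal U$, show that $\mathcal U$ contains the half-spaces $\{\theta>\theta(a)\}$ and $\{\theta<-\theta(a)\}$. As $r\ge2$, there is a non-zero $w\in\ker\theta$. The lines $a+\RR w$ and $-a+\RR w$ lie in the closures of these half-spaces, so $h$ maps them to geodesics of constant speed. Hence the function
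\[\varphi(t)=d\big(h(a+tw),h(-a+tw)\big)\]
is convex on $\RR$. It is bounded because $h$ is Lipschitz, so it is constant.

For large $t$, every root with $\alpha(w)\ne0$ satisfies $|\alpha|>|\alpha(a)|$ along the segment $[-a+tw,a+tw]$. By Lemma \ref{l:roots}(1), this segment lies in $\mathcal U$, and so does a convex neighbourhood of it. Therefore $\varphi(0)=\varphi(t)\ge2c_0|a|$, which is \eqref{e:lower}.

If $g$ were not a quasi-isometric embedding, there would be points $x_n,x_n'$ with $d(g(x_n),g(x_n'))<d(x_n,x'_n)/n-n$. The cone with base points $x_n$ and scales $R_n=d(x_n,x_n')$ would violate \eqref{e:lower}. So $g$ is a quasi-isometric embedding.

Finally, \cite[Theorem 1.8(2)]{FW} states that a quasi-isometric embedding between irreducible symmetric spaces or Euclidean buildings of the same rank $r\ge2$ is at bounded distance from a totally geodesic embedding, provided that all pattern embeddings are conformal. For spaces of the same type this proviso holds by Lemma \ref{l:roots}(4). \qed

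\subsection{Proof of Theorem \ref{t:split}}
Now $X$ and $Y$ have the same type, $Z$ is a point, and $g=f$. After a bounded perturbation $f$ is Lipschitz \cite[Section 2.5]{Ben}. Write $\A=\bigoplus\A_i$, and denote the $Y_j$-component of a map by a subscript $j$. As is done for quasi-isometries in \cite{KL,KKL}, we first split the maps between cones.

\begin{lem}\label{l:flatsplit}
Suppose that $h=f_\omega\iota$ is bi-Lipschitz on $\A$. There is a permutation $\sigma$ such that, for each $i$, the factors $X_i$ and $Y_{\sigma(i)}$ have the same type and $h_{\sigma(i)}(p)$ depends only on $p_i$.
\end{lem}
\begin{proof}
Let $p\notin E$, and work with germs at $p$ and at $h(p)$. By Lemma \ref{l:walls}(2), each sector with tip $p$ is sent to a union of sectors. The two model flats have equally many sectors, so $h$ induces a bijection on sectors. Two sectors are adjacent exactly when their intersection has dimension $r-1$, so this bijection preserves gallery distance. The half-spaces bounded by walls are recognized from the gallery distance: each consists of the sectors closer to one of two adjacent sectors than to the other. Thus $h$ sends the germ of each wall through $p$ onto the germ of a wall.

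Let $V$ be a ball mapped into an apartment, and let $q\in V$. By connectedness, $h$ maps $V\cap(q+\ker\alpha)$ onto an open subset of a single wall. This wall varies continuously with $q$, so its direction is constant. Hence all the differentials of $h$ on $V$ induce the same bijection between the two patterns. By Lemma \ref{l:roots}(4), they map each $\A_i$ onto the model flat of a factor $Y_{\sigma(i)}$ of the same type, for one permutation $\sigma$.

Since $\A\setminus E$ is connected, $\sigma$ does not depend on $V$. For $l\ne i$, the component $h_{\sigma(i)}$ is then constant along lines parallel to $\A_l$ that miss $E$. By continuity it is constant along all such lines.
\end{proof}

\begin{lem}\label{l:pin}
Let $X_i$ and $Y_j$ have the same rank, and let $F,F':(X_i)_\omega\to (Y_j)_\omega$ be maps at finite distance from each other. Let $\iota,\iota'$ be charts with $\iota(0)=\iota'(0)=x$. Suppose that $F\iota$ and $F\iota'$ are bi-Lipschitz and that their images meet in a single point, and suppose the same for $F'$. Then $F(x)=F'(x)$.
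\end{lem}
\begin{proof}
Let $y\in F\iota(\A_i)$ and let $N$ be a large cube centred at $0$. The geodesic homotopy from $F\iota$ to $F'\iota$ keeps $\partial N$ away from $y$. So the two maps give the same local class at $y$, and this class is non-zero by Theorem \ref{t:KL}(3). Hence $y\in F'\iota(\A_i)$. By symmetry $F\iota$ and $F'\iota$ have the same image. The same holds for $\iota'$, so the two intersection points agree.
\end{proof}

\noindent\emph{Step 1: every $f_\omega$ is a product map, up to a permutation of the factors.}
Fix finite sets $P_i\subset(X_i)_\omega$. For each $i$ and each point of $P_i$, draw two independent random charts sending $0$ to that point, with $D=\{0\}$. By Remarks \ref{r:point} and \ref{r:joint}, we may assume that $f_\omega$ is bi-Lipschitz on each product of these charts. Each product then has a permutation, by Lemma \ref{l:flatsplit}.

Suppose that two products differ only in the $l$-th component. For $i\ne l$, their restrictions to $\A_i$ are at finite distance, so their images under $f_\omega$ are unbounded in the same factor of $Y_\omega$. The two permutations thus agree off $l$, and so are equal. Changing one component at a time, we see that all products have the same permutation $\sigma$.

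Let $x,x'\in\prod P_l$ satisfy $x_i=x_i'$. Let $F,F'$ be the restrictions of $(f_\omega)_{\sigma(i)}$ to the copies of $(X_i)_\omega$ through $x$ and $x'$. We check that Lemma \ref{l:pin} applies to the two charts at $x_i$. Along these charts the other components of $f_\omega$ are constant, so $F$ and $F'$ are bi-Lipschitz on them. The images meet in a single point by \eqref{e:b}, applied to two products centred at $x$ (or at $x'$) with no common component.

Hence $(f_\omega)_{\sigma(i)}$ depends only on the $i$-th coordinate on $\prod P_l$. There are finitely many permutations, so one of them serves for arbitrarily large finite sets $P_l$, and thus for all of $X_\omega$.

\smallskip\noindent\emph{Step 2: the permutation does not depend on the cone.}
Let $B_i(z,R)$ be the ball of radius $R$ about $z$ in the copy of $X_i$ through $z$, and put
\[\delta_{ij}(z,R)=R^{-1}\diam f_j(B_i(z,R)).\]
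Consider any sequence $(z_n,R_n)$ with $R_n\to\infty$. By Step 1 and Remark \ref{r:point}, the ultralimit of these matrices has entries at least $c_0$ along a permutation, and zero elsewhere. So there is $R_0$ such that, for all $z$ and all $R\ge R_0$, the entries exceed $2c_0/3$ along some permutation and are less than $c_0/3$ elsewhere.

The entries are continuous on the connected set $X\times[R_0,\infty)$, so this permutation is constant. Renumber the $Y_j$ so that it is the identity. By Lemma \ref{l:flatsplit}, $X_i$ and $Y_i$ have the same type.

\smallskip\noindent\emph{Step 3: $f$ is at bounded distance from a product map.}
Fix $i$ and write $X=X_i\times X'$. For $z,z'\in X'$, the number
\[\Delta(z,z')=\sup_{x\in X_i}d\big(f_i(x,z),f_i(x,z')\big)\]
is finite, since $f$ is Lipschitz. Suppose that $R_n=\Delta(z_n,z_n')\to\infty$. Choose $x_n\in X_i$ at which the distance is at least $R_n/2$, and take cones with scales $R_n$ and base points $x_n$.

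The maps $f_i(\cdot,z_n)$ and $f_i(\cdot,z_n')$ converge to maps $F,F':(X_i)_\omega\to(Y_i)_\omega$. These are at distance at most $1$, and they differ at the base point. By Step 2, the other components of the uniformly regular maps $f(\cdot,z_n)$ and $f(\cdot,z_n')$ converge to constants. Apply Remarks \ref{r:point} and \ref{r:joint} to these two sequences, with domain $X_i$. We get two charts at the base point that satisfy the hypotheses of Lemma \ref{l:pin}, a contradiction.

So $\Delta$ is bounded for each $i$, and $f$ is at bounded distance from a product of maps $X_i\to Y_i$. This product is regular, so each of its factors is regular. Theorem \ref{t:rigid} applies to those of rank at least two. \qed

\section{Further questions}
\begin{question}\label{q:exotic}
Let $X$ and $Y$ be irreducible model spaces of the same rank $r\ge2$. Is every coarse embedding $X\to Y$ quasi-isometric?
\end{question}
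Theorems \ref{t:pattern} and \ref{t:rigid} leave only the pairs that admit a non-conformal pattern embedding, such as the types $A_r$ and $C_r$. For these, Fisher and Whyte \cite{FW} construct quasi-isometric embeddings that bend flats. So Lemma \ref{l:homothety} fails, and we lose the convexity of the function $\varphi$.

\begin{question}
In Theorem \ref{t:main}(2), suppose that $Z'$ and $Z$ are finitely generated groups. Must there be a regular map $Z'\to Z$?
\end{question}
The answer is yes for abelian groups, where it is decided by growth.

\end{document}
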